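\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Span}{span}

\title{The unit conjecture beyond unique products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the unit conjecture, over every field, for an infinite family of torsion-free polycyclic groups that do not have unique products. This answers a question of Gardam. The family includes the supersoluble Fibonacci group $F(3,4)$. We also prove that an amenable group has unique products if and only if it is locally indicable. Finally, we determine exactly which torsion-free supersoluble groups of Hirsch length at most three satisfy the unit conjecture. The answer does not depend on the field. No proof uses a computer.
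\end{abstract}

\section{Introduction}

Let $K$ be a field and $G$ a torsion-free group. A unit of $K[G]$ is \emph{trivial} if it has the form $\lambda g$ with $\lambda\in K^\times$ and $g\in G$. The unit conjecture for $K[G]$ says that all units are trivial. The group $G$ has \emph{unique products} if, for all non-empty finite $X,Y\subseteq G$, some element has exactly one expression $xy$ with $x\in X$ and $y\in Y$. It is \emph{locally indicable} if every non-trivial finitely generated subgroup maps onto $\Z$. The following implications are classical \cite{Hig,BH,Bow,Str}:
\begin{equation}\label{eq:chain}
\text{locally indicable}\Rightarrow\text{left-orderable}\Rightarrow\text{diffuse}
\Rightarrow\text{unique products}\Rightarrow\text{trivial units}.
\end{equation}

\subsection*{Previous results}

Rips and Segev \cite{RS} found the first torsion-free groups without unique products. Promislow \cite{Pro} showed that Passman's fours group
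\[
P=\langle a,b\mid ab^2a^{-1}=b^{-2},\ ba^2b^{-1}=a^{-2}\rangle
\]
is another. Craven and Pappas \cite{CP} set out to prove the unit conjecture beyond unique product groups. For a supersoluble group with an infinite dihedral quotient, they split a unit into linear factors and studied the resulting denominators. They proved that $K[P]$ has no non-trivial unit of length at most $3$.

The conjecture turned out to be false for $P$. Non-trivial units were found by Gardam over $\mathbb F_2$ \cite{G1}, by Murray in every positive characteristic \cite{Mur}, and by Gardam over $\mathbb C$ \cite{G2}. Very recently O'Neill and Astra \cite{OA} found one over $\Z$; see also Bartholdi and Mikhailov \cite{BM}. Gardam \cite{G2} also found a non-trivial unit over $\mathbb F_2$ for a second amalgam of two Klein bottle groups.

On the positive side, unique products remained the limit of what was known, and two questions about \eqref{eq:chain} stayed open.

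\begin{enumerate}
\item \emph{Does some torsion-free group without unique products satisfy the unit conjecture over some field?} This is Question~2 of \cite{G1}. Dietrich, Lee, Nies and Vinyals \cite{DLNV} record that no example is known. They propose as a candidate the Fibonacci group
\[
H_4=F(3,4)=\langle x_1,x_2,x_3,x_4\mid x_1^2=x_2^2=x_3^2=x_4^2=x_1x_2x_3x_4\rangle ,
\]
which they show does not have unique products.

\item \emph{Is every amenable group with unique products left-orderable?} See \cite[Question~4.1.11]{DNR}. Morris \cite{Mor} proved that amenable left-orderable groups are locally indicable, and Linnell and Morris \cite{LM} extended this to diffuse groups. Kionke and Raimbault \cite[Question~1]{KR} asked whether unique products imply diffuseness, noting that this was unknown even for crystallographic groups. The failure of unique products had been established for particular amenable groups and families \cite{Pro,Car,NS,DLNV}.
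\end{enumerate}

\subsection*{New results}

We answer both questions in the affirmative.

\begin{mainthm}\label{thm:A}
Let $G$ be a torsion-free group with a normal subgroup $N\cong\Z^d$ such that $G/N$ is infinite dihedral, generated by involutions $Na$ and $Nb$. Let $A,B\in\mathrm{GL}_d(\Z)$ describe conjugation by $a$ and $b$ on $N$. Suppose that every complex eigenvalue of $A+B$ has absolute value at least $2$. Then $K[G]$ has only trivial units, for every field $K$.
\end{mainthm}

\begin{mainthm}\label{thm:B}
An amenable group has unique products if and only if it is locally indicable. Thus the first four properties in \eqref{eq:chain} are equivalent for amenable groups.
\end{mainthm}

In particular, a virtually polycyclic group has unique products if and only if it is poly-$\Z$. No non-trivial finitely generated amenable group with finite abelianization has unique products.

For $k,l\in\Z$ define
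\[
\Gamma(k,l)=\langle a,b\mid [a^2,b^2]=1,\ \ ab^2a^{-1}=b^{-2}a^{4k},\ \ ba^2b^{-1}=a^{-2}b^{4l}\rangle .
\]
These groups are torsion-free and polycyclic of Hirsch length three, and $\Gamma(0,0)=P$.

\begin{mainthm}\label{thm:C}
Let $G$ be a torsion-free virtually polycyclic group of Hirsch length at most three that maps onto $\Z$ or onto the infinite dihedral group. (Such a map exists if $G\ne1$ is supersoluble, or if $G$ is not virtually nilpotent.)
\begin{enumerate}
\item If $G$ has infinite abelianization, then $G$ has unique products, and $K[G]$ has only trivial units for every field $K$.
\item If $G\cong\Gamma(k,0)$ for some $k$, then $\Z[G]$ has non-trivial units, and so does $K[G]$ for every field $K$.
\item In all other cases $G$ does not have unique products, but $K[G]$ has only trivial units for every field $K$.
\end{enumerate}
\end{mainthm}

Part (1) is classical, and part (2) for $k=0$ is the theorem of \cite{OA,BM}.

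\begin{maincor}\label{cor:D}
Let $K$ be any field.
\begin{enumerate}
\item $K[\Gamma(k,l)]$ has only trivial units if and only if $kl\neq0$, whereas $\Gamma(k,l)$ has unique products if and only if $kl=1$.
\item $K[H_4]$ has only trivial units.
\item If $G$ is the fundamental group of a closed Sol $3$-manifold, then $K[G]$ has only trivial units.
\end{enumerate}
\end{maincor}

We do not decide the unit conjecture for the remaining groups of Hirsch length three. These are the Nil-manifold groups with base orbifold $S^2(3,3,3)$, $S^2(2,4,4)$ or $S^2(2,3,6)$.

Theorem~\ref{thm:B} is proved in Section~\ref{sec:amenable}, independently of the rest. The proof of Theorem~\ref{thm:A} occupies Sections~\ref{sec:linear}--\ref{sec:proofA} and starts from the splitting used by Craven and Pappas. We attach a canonical denominator to each partial product of the linear factors. We show that the widths of the Newton polytopes of these denominators satisfy a convexity inequality. For a unit of $K[G]$ the widths vanish at both ends of the sequence, and a maximum principle makes them vanish throughout. This treats all lengths at once.

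\section{Amenable groups with unique products}\label{sec:amenable}

Let $G$ be amenable with unique products. Then $G$ is torsion-free, since a non-trivial finite subgroup has no unique product with itself.

\begin{lemma}\label{lem:cone}
Let $S=S^{-1}$ be a finite subset of $G\setminus\{1\}$. There is a set $U\subseteq G$ such that
\begin{enumerate}
\item[(i)] for each $s\in S$, exactly one of $s$ and $s^{-1}$ lies in $U$;
\item[(ii)] there are no $s,t,u\in S\cap U$ with $stu=1$.
\end{enumerate}
\end{lemma}

The proof uses a weighted form of the standard argument that a graph of large average degree has a subgraph of large minimum degree.

\begin{proof}
Let $T_1,\dots,T_r$ list first the pairs $\{1,s\}$ with $s\in S$, and then the triples $\{1,s,st\}$ with $s,t,st\in S$. For a finite set $X\subseteq G$, let $n_i(X)$ be the number of $g\in G$ with $gT_i\subseteq X$. Put
\[
\delta(X)=|X|-\sum_{i=1}^r3^{r-i}\bigl(|X|-n_i(X)\bigr)\in\Z .
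\]
By F\o lner's criterion there are non-empty finite sets $X$ for which all the ratios $n_i(X)/|X|$ are as close to $1$ as we like. Hence $\delta(X)>0$ for some $X$. Fix such an $X$ that is minimal under inclusion. It is non-empty, as $\delta(\emptyset)=0$.

For $x\in X$ put
\[
m_i(x)=n_i(X)-n_i(X\setminus\{x\})=\#\{t\in T_i: t^{-1}T_i\subseteq x^{-1}X\}.
\]
By minimality $\delta(X)-\delta(X\setminus\{x\})\geq1$. This says that
\[
\sum_{i=1}^r3^{r-i}\bigl(m_i(x)-1\bigr)\geq0 .
\]
We have $-1\le m_i(x)-1\le2$ and $2\sum_{j>i}3^{r-j}<3^{r-i}$. Therefore, for every $x\in X$ and every $i$,
\begin{equation}\label{eq:lex}
m_1(x)=\dots=m_{i-1}(x)=1\quad\Longrightarrow\quad m_i(x)\geq1 .
\end{equation}

Now choose $x,y\in X$ such that $x\cdot y^{-1}$ is a unique product in $X\cdot X^{-1}$. Put $U=x^{-1}X$ and $U'=y^{-1}X$. If $g\in U\cap U'$, then $xy^{-1}=(xg)(yg)^{-1}$ with $xg,yg\in X$, so $g=1$. Thus $U\cap U'=\{1\}$.

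For a pair $T_i=\{1,s\}$ we have
\[
m_i(x)=|U\cap\{s,s^{-1}\}|,\qquad m_i(y)=|U'\cap\{s,s^{-1}\}|,
\]
and so $m_i(x)+m_i(y)\leq2$. Apply \eqref{eq:lex} to both $x$ and $y$. By induction on $i$, we get $m_i(x)=m_i(y)=1$ for all the pairs. This proves (i).

For a triple $T_i$ and distinct $t,t'\in T_i$, write $t\to t'$ if $t^{-1}t'\in U$. By (i) this is a tournament on $T_i$. The number $m_i(x)$ counts its sources, so $m_i(x)\le1$. Continuing the induction with \eqref{eq:lex} gives $m_i(x)=1$ for all the triples. Elements $s,t,u$ as in (ii) would give the cycle $1\to s\to st\to1$, which has no source. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Conditions (i) and (ii) define closed subsets of the compact space $\{0,1\}^G$, and these shrink as $S$ grows. So one set $U\subseteq G\setminus\{1\}$ satisfies them for every $S$. Then $G\setminus\{1\}=U\sqcup U^{-1}$. If $s,t\in U$, then $st\ne1$ by (i) and $(st)^{-1}\notin U$ by (ii), so $st\in U$. Hence $U$ is the positive cone of a left order on $G$. Amenable left-orderable groups are locally indicable by Morris's theorem \cite{Mor}. The converse is part of \eqref{eq:chain}.
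\end{proof}

\section{Linear factors}\label{sec:linear}

In Sections~\ref{sec:linear} and~\ref{sec:cuts}, let $G,N,a,b$ be as in Theorem~\ref{thm:A}, but with no assumption on eigenvalues. Put $\Lambda=K[G]$ and $R=K[N]$. The Laurent polynomial ring $R$ is a unique factorization domain with only trivial units. Let $F$ be its field of fractions.

Let $W=\{1,a,b,ab,ba,\dots\}$ be the set of alternating words in $a$ and $b$. It is a transversal for $N$ in $G$. Inverting the non-zero elements of $R$ gives the crossed product
\[
\Lambda_F=\bigoplus_{w\in W}Fw\ \supseteq\ \bigoplus_{w\in W}Rw=\Lambda .
\]
The \emph{length} of a non-zero element of $\Lambda_F$ is the greatest length of a word that occurs in it. For $s\in\{a,b\}$ and $\varphi\in F$ write $\varphi^s=s\varphi s^{-1}$. Since $s^2\in N$, we have $(\varphi^s)^s=\varphi$. Let $D_s$ be the subring $F+Fs$.

Put $V=\Hom(N,\R)$, with the natural action of $G/N$, and let $V^s$ be the subspace fixed by $s$. For $\xi\in V$ and $0\ne\varphi\in R$ let
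\[
\deg_\xi\varphi=\max\{\xi(e):e\in\supp\varphi\}.
\]
This is additive on products, so it extends to a homomorphism $F^\times\to\R$. It is continuous in $\xi$. The degree of a sum of two elements of different degrees is the larger degree. Define the \emph{width} of $\varphi\in F^\times$ by
\[
|\varphi|_\xi=\deg_\xi\varphi+\deg_{-\xi}\varphi .
\]
Width is additive on products, vanishes on $R^\times$, and satisfies $|\varphi^s|_\xi=|\varphi|_{s\xi}$. It can be negative on $F^\times$. However, \emph{if $0\neq\varphi\in R$, then $\xi\mapsto|\varphi|_\xi$ is a seminorm on $V$}.

A \emph{linear factor of type $s$} is an element $g=\alpha+\beta s$ with $\alpha,\beta\in F$ and $\beta\neq0$. For such $g$ put
\[
\Delta=\alpha\alpha^s-\beta\beta^ss^2,\qquad
p(g)=\frac{\alpha\alpha^s}{\Delta},\qquad
q(g)=\frac{\beta\beta^ss^2}{\Delta}.
\]
The next lemma shows that this makes sense. It is where torsion-freeness is used.

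\begin{lemma}\label{lem:factor}
We have $\Delta\ne0$, and $D_s$ is a division ring. Moreover:
\begin{enumerate}
\item[(a)] $|q(g)|_\xi\le0$ for all $\xi\in V^s$;
\item[(b)] if $\alpha\neq0$, then $|p(g)|_\xi+|q(g)|_\xi<0$ for some $\xi\in V^s$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\alpha=0$, then $\Delta\ne0$ and $q(g)=-1$. Suppose $\alpha\ne0$, and put $\chi=\beta\beta^ss^2/(\alpha\alpha^s)$. Write $\beta/\alpha=\varphi/\psi$ with $\varphi,\psi\in R$, and let $E=(\supp\varphi)(\supp\psi)^{-1}$, a finite subset of $N$. For each $\xi\in V^s$ there is $e\in E$ with $\deg_\xi(\beta/\alpha)=\xi(e)$, and then
\[
\deg_\xi\chi=2\xi(e)+\xi(s^2)=\xi\bigl((es)^2\bigr).
\]
The element $(es)^2=ee^ss^2$ of $N$ is fixed by $s$. It is non-trivial because $G$ is torsion-free. Evaluation at it is therefore a non-zero linear functional on $V^s$: if $\eta\in V$ does not vanish on it, neither does $\eta+s\eta$. So $\deg_\xi\chi\ne0$ for all $\xi\in V^s$ outside finitely many hyperplanes. In particular $\chi\ne1$, and so $\Delta\neq0$.

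We have $p(g)=1/(1-\chi)$ and $q(g)=\chi/(1-\chi)$. When $\deg_\xi\chi\neq0$, we have $\deg_\xi(1-\chi)=\max(0,\deg_\xi\chi)$. Then one of $\deg_\xi p(g)$ and $\deg_\xi q(g)$ is zero and the other is negative. By continuity both are at most $0$ on all of $V^s$. This gives (a) and (b).

Finally, $\Delta$ is central in $D_s$, and $\Delta^{-1}(\alpha^s-\beta s)$ is a two-sided inverse of $g$.
\end{proof}

An \emph{alternating product} is a product $g_n\cdots g_1$, with $n\geq1$, in which $g_j$ is a linear factor of type $s_j$ and $s_{j+1}\ne s_j$. It has length exactly $n$, since the word $s_n\cdots s_1$ has non-zero coefficient.

The following lemma goes back to Cohn \cite{Cohn} and is a form of the splitting theorem of \cite{CP}. We include the short proof.

\begin{lemma}\label{lem:split}
Every unit of $\Lambda_F$ lies in $F$ or is an alternating product.
\end{lemma}

\begin{proof}
Let $u$ be a unit of length $m\geq1$. Then $u^{-1}\notin F$. Take a longest word of $u$ and a longest word of $u^{-1}$. If their concatenation were alternating, it would have non-zero coefficient in $uu^{-1}=1$. So all longest words of $u$ end in the same letter $s$, and $u$ has a unique longest word $ws$.

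Write $u=wg+u'$, where $g$ is a linear factor of type $s$ and neither $w$ nor $ws$ occurs in $u'$. Each word of $u'$ has length at most $m-2$, or has length $m-1$ and ends in $s$. Hence $ug^{-1}=w+u'g^{-1}$ has length at most $m-1$. By induction $u$ is a product of elements of $D_a^\times\cup D_b^\times$. A shortest such product is alternating.
\end{proof}

\section{Denominators and an exchange relation}\label{sec:cuts}

We regard $\Lambda_F$ as a left vector space over $F$, so that right multiplications are linear. For a word $x\ne1$, let $W_x\subset W$ be the set of words beginning with $x$. A unit $r$ of $\Lambda_F$ gives a decomposition
\[
\Lambda_F=X\oplus Y,\qquad X=\Span_F(W_x\,r),\qquad Y=\Span_F\bigl((W\setminus W_x)\,r\bigr).
\]
We measure how far this is from being a decomposition of $\Lambda$. For a prime element $\pi$ of $R$, let $R_\pi$ be the discrete valuation ring obtained by localizing at the prime ideal $(\pi)$. Put $L_\pi=\bigoplus_wR_\pi w$. Define $\tau_x(r)\in R\setminus\{0\}$, up to a unit of $R$, by
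\begin{equation}\label{eq:tau}
\ord_\pi\tau_x(r)=\operatorname{length}_{R_\pi}\frac{L_\pi}{(L_\pi\cap X)\oplus(L_\pi\cap Y)}\qquad\text{for all }\pi .
\end{equation}
We check that this is well defined by giving a formula for it.

Let $\Pi_0$ be the coordinate projection onto $\Span_FW_x$. The projection onto $X$ along $Y$ is $\Pi(v)=\Pi_0(vr^{-1})r$. If $w$ is a sufficiently long word, then $wr^{-1}$ is supported in $W_x$ or in its complement, according as $w\in W_x$ or not. So $\Pi(w)\in\{w,0\}$ for all but finitely many $w$. Let $M$ be the span of the words of length at most $m$. For all large $m$, the projection $\Pi$ preserves $M$, and it fixes or kills each longer word. The quotient in \eqref{eq:tau} can therefore be computed inside the finite-dimensional space $M$.

The words give a basis of the exterior algebra $\bigwedge M$. For $0\ne\omega\in\bigwedge M$, let $[\omega]\in F^\times/R^\times$ be its \emph{content}: $\ord_\pi[\omega]$ is the least $\pi$-adic valuation of a coordinate of $\omega$. Inside square brackets we write wedge products by juxtaposition. Let $\mu$ and $\nu$ be the wedge products of bases of $X\cap M$ and $Y\cap M$. Then
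\begin{equation}\label{eq:content}
\tau_x(r)=\frac{[\mu\nu]}{[\mu][\nu]} .
\end{equation}
Indeed, the right side does not depend on the bases. To find its valuation at $\pi$, use $R_\pi$-bases of $L_\pi\cap X\cap M$ and $L_\pi\cap Y\cap M$. Each of these modules is a direct summand of $L_\pi\cap M$, so $[\mu]$ and $[\nu]$ have valuation $0$. The valuation of the determinant $[\mu\nu]$ is the length in \eqref{eq:tau}.

Equalities involving contents or the elements $\tau_x(r)$ are always meant up to $R^\times$. We need two facts about contents. For $\omega,\omega'\in\bigwedge M$, vectors $v,v'\in M$, and a wedge product of vectors $\mu$,
\begin{equation}\label{eq:submod}
\frac{[\omega\omega']}{[\omega][\omega']}\in R,
\qquad\qquad
\frac{[\mu]\,[\mu vv']}{[\mu v]\,[\mu v']}\in R,
\end{equation}
provided the wedge products are non-zero. The first is clear. For the second, work at a prime $\pi$. Rescale $\mu$ so that it is the wedge product of part of an $R_\pi$-basis of $L_\pi\cap M$. The assertion then becomes the first one, for the images of $v$ and $v'$ in the quotient by the span of that part.

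\begin{lemma}\label{lem:basic}
Let $r$ be a unit of $\Lambda_F$. The following statements hold, and also hold with $a$ and $b$ interchanged.
\begin{enumerate}
\item[(a)] If $r$ is a unit of $\Lambda$, then $\tau_a(r)=1$.
\item[(b)] $\tau_a(r)^a=\tau_a(r)$ and $\tau_b(r)^a=\tau_{ab}(r)$.
\item[(c)] If $g\in D_a^\times$, then $\tau_b(gr)=\tau_b(r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In this case $Wr$ is an $R$-basis of $\Lambda$.

(b) Left multiplication by $a$ is semilinear with respect to $\varphi\mapsto\varphi^a$. It carries $L_\pi$ onto $L_{\pi^a}$ and commutes with right multiplication by $r$. Modulo $N$, it interchanges $W_a$ with its complement and carries $W_b$ onto $W_{ab}$. Now apply \eqref{eq:tau}.

(c) The spans of $W_b$ and of $W\setminus W_b$ are stable under right multiplication by $D_a$.
\end{proof}

\begin{prop}[Exchange relation]\label{prop:exchange}
Let $r$ be a unit of $\Lambda_F$ and let $g$ be a linear factor of type $a$. Then
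\[
\tau_a(r)\,\tau_a(gr)\,p(g)\in R,
\qquad
\tau_a(r)\,\tau_a(gr)\,q(g)\in\tau_b(r)\,\tau_b(r)^a\,R .
\]
The same holds with $a$ and $b$ interchanged.
\end{prop}

\begin{proof}
Write $g=\alpha+\beta a$. The partition $W=W_b\sqcup\{1,a\}\sqcup W_{ab}$ gives
\[
\Lambda_F=X_-\oplus Fv_0\oplus Fv_1\oplus X_+,
\]
where $X_-=\Span_F(W_br)$, $v_0=r$, $v_1=ar$ and $X_+=\Span_F(W_{ab}r)$. The spans of $W_b$ and $W_{ab}$ are right $D_a$-modules. So replacing $r$ by $gr$ leaves $X_-$ and $X_+$ unchanged, and replaces $v_0,v_1$ by
\[
v_0'=gr=\alpha v_0+\beta v_1,\qquad v_1'=agr=\beta^aa^2v_0+\alpha^av_1 .
\]
This change of basis has determinant $\Delta$.

Take $m$ so large that $M$ contains $v_0$ and $v_1$, and \eqref{eq:content} applies to all four elements displayed below. The projections onto $X_-$ and $X_+$ preserve $M$, so
\[
M=(X_-\cap M)\oplus Fv_0\oplus Fv_1\oplus(X_+\cap M).
\]
Let $\mu$ and $\nu$ be wedge products of bases of $X_-\cap M$ and $X_+\cap M$, and put $\kappa=[\mu v_0v_1\nu]$. By \eqref{eq:content},
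\begin{gather*}
\tau_a(r)=\frac{\kappa}{[\mu v_0][v_1\nu]},\qquad
\tau_a(gr)=\frac{\Delta \kappa}{[\mu v_0'][v_1'\nu]},\\
\tau_b(r)=\frac{\kappa}{[\mu][v_0v_1\nu]},\qquad
\tau_{ab}(r)=\frac{\kappa}{[\mu v_0v_1][\nu]} .
\end{gather*}

The first assertion is trivial if $\alpha=0$. Otherwise $[\mu v_0'v_1\nu]=\alpha\kappa$ and $[\mu v_0v_1'\nu]=\alpha^a\kappa$. Hence
\[
\tau_a(r)\tau_a(gr)\,p(g)=
\frac{[\mu v_0'v_1\nu]}{[\mu v_0'][v_1\nu]}\cdot\frac{[\mu v_0v_1'\nu]}{[\mu v_0][v_1'\nu]},
\]
which lies in $R$ by \eqref{eq:submod}.

For the second assertion, note that $[\mu v_0v_0']=\beta[\mu v_0v_1]$ and $[v_1v_1'\nu]=\beta^aa^2[v_0v_1\nu]$. Hence
\[
\frac{\tau_a(r)\tau_a(gr)\,q(g)}{\tau_b(r)\tau_{ab}(r)}=
\frac{[\mu][\mu v_0v_0']}{[\mu v_0][\mu v_0']}\cdot\frac{[\nu][v_1v_1'\nu]}{[v_1\nu][v_1'\nu]} .
\]
This also lies in $R$ by \eqref{eq:submod}. Finally, $\tau_{ab}(r)=\tau_b(r)^a$ by Lemma~\ref{lem:basic}(b).
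\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

Let $u$ be a unit of $\Lambda$. If $u\in Fw$ for some word $w$, then $uw^{-1}$ and its inverse lie in $F\cap\Lambda=R$, so $u$ is trivial. By Lemma~\ref{lem:split} we may therefore assume that $u=g_n\cdots g_1$ is an alternating product, with $g_j=\alpha_j+\beta_js_j$. It suffices to prove that every $\alpha_j$ is zero.

Extend $(s_j)$ to an alternating sequence indexed by $\Z$. Put $r_0=1$ and $r_j=g_j\cdots g_1$, and define
\[
t_{-1}=1,\qquad t_j=\tau_{s_j}(r_j)\quad(0\le j\le n).
\]
Lemma~\ref{lem:basic}(a) and (c) give $\tau_{s_{j-1}}(r_j)=t_{j-1}$ for $0\le j\le n$. Since $r_0=1$ and $r_n=u$ are units of $\Lambda$, we have
\begin{equation}\label{eq:boundary}
t_{-1}=t_0=t_{n-1}=t_n=1 .
\end{equation}
Apply Proposition~\ref{prop:exchange} to $r_j$ and $g_{j+1}$. For $0\le j\le n-1$ it gives
\begin{equation}\label{eq:rec}
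t_{j-1}\,t_{j+1}\,p(g_{j+1})\in R,\qquad
t_{j-1}\,t_{j+1}\,q(g_{j+1})\in t_j\,t_j^{\,s_{j+1}}R .
\end{equation}

\medskip\noindent\emph{Step 1: convexity.}
Define $C\colon V\to V$ by $C\xi=\frac12(a\xi+b\xi)$. Let $0\le j\le n-1$ and $\xi\in V^{s_{j+1}}$. Take widths in the second relation of \eqref{eq:rec}. Non-zero elements of $R$ have non-negative width, and $|q(g_{j+1})|_\xi\le0$ by Lemma~\ref{lem:factor}(a). So
\[
|t_{j-1}|_\xi+|t_{j+1}|_\xi\ \geq\ |t_j|_\xi+|t_j|_{s_{j+1}\xi}\ =\ 2|t_j|_\xi .
\]
By Lemma~\ref{lem:basic}(b), the seminorm $\eta\mapsto|t_j|_\eta$ is invariant under $s_j$. Since $C\xi=\frac12(\xi+s_j\xi)$, the triangle inequality gives $|t_j|_{C\xi}\le|t_j|_\xi$. Therefore
\begin{equation}\label{eq:convex}
|t_j|_{C\xi}\ \le\ \tfrac12\bigl(|t_{j-1}|_\xi+|t_{j+1}|_\xi\bigr)
\qquad(0\le j\le n-1,\ \ \xi\in V^{s_{j+1}}).
\end{equation}

\medskip\noindent\emph{Step 2: a maximum principle.}
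The eigenvalues of $C$ are those of $\frac12(A+B)$. By hypothesis $C$ is invertible, and $C^{-1}$ has spectral radius at most $1$. Also $C$ maps $V^a$ into $V^b$ and $V^b$ into $V^a$. These two spaces thus have the same dimension, and $C^{-1}$ interchanges them.

Put $h_j=(j+1)(n-j)$. Then $h_{-1}=h_n=0$. For $0\le j\le n-1$ we have $h_j>0$ and
\[
\tfrac12(h_{j-1}+h_{j+1})=h_j-1\le\lambda h_j,
\qquad\text{where }\lambda=1-\frac1{\max_ih_i}<1 .
\]
The spectral radius of an operator is the infimum of its operator norms over all norms on the space. So we can choose a norm on $V$ with $\lambda\|C^{-1}\|<1$.

Let $H\geq0$ be the least number such that
\[
|t_j|_\eta\le Hh_j\|\eta\|\qquad\text{for all }-1\le j\le n\text{ and }\eta\in V^{s_j}.
\]
Such a number exists because $t_{-1}=t_n=1$. For $0\le j\le n-1$ and $\eta\in V^{s_j}$, apply \eqref{eq:convex} with $\xi=C^{-1}\eta$. This gives
\[
|t_j|_\eta\le\tfrac12H(h_{j-1}+h_{j+1})\|C^{-1}\eta\|\le\lambda\|C^{-1}\|\,Hh_j\|\eta\| .
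\]
Thus $H\le\lambda\|C^{-1}\|H$, and so $H=0$. We have shown that $|t_j|_\eta=0$ for all $j$ and all $\eta\in V^{s_j}$.

\medskip\noindent\emph{Step 3: conclusion.}
Suppose $\alpha_{j+1}\neq0$ for some $0\le j\le n-1$. By Lemma~\ref{lem:factor}(b), there is $\xi\in V^{s_{j+1}}$ for which $p(g_{j+1})$ or $q(g_{j+1})$ has negative width. By Step~2, $|t_{j-1}t_{j+1}|_\xi=0$. Then \eqref{eq:rec} exhibits a non-zero element of $R$ of negative width, which is impossible. So every $\alpha_j$ is zero, and $u$ is trivial.\qed

\begin{remark}
The eigenvalue hypothesis was used only in Step~2. Without it, the argument still shows that units of length $n\le3$ are trivial, which for $G=P$ is the main theorem of \cite{CP}. For $n\le2$, all $t_j$ equal $1$ by \eqref{eq:boundary}, and Step~3 applies. For $n=3$ we have $t_0=t_2=1$, so Step~3 gives $\alpha_2=0$. Then $q(g_2)=-1$, and \eqref{eq:rec} forces $t_1=1$ as well.
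\end{remark}

\section{Non-trivial units for $\Gamma(k,0)$}

Let $N$ be free abelian on $x$ and $y$. Adjoin an element $a$ with $a^2=x$ and $aya^{-1}=y^{-1}x^{2k}$. The result is a Klein bottle group, since $a$ inverts $yx^{-k}$. Adjoining instead an element $b$ with $b^2=y$ and $bxb^{-1}=x^{-1}y^{2l}$ gives another Klein bottle group. The amalgam of these two groups over $N$ is $\Gamma(k,l)$. So $\Gamma(k,l)$ is torsion-free, $\Gamma(k,l)/N$ is infinite dihedral, and Section~\ref{sec:linear} applies.

\begin{prop}\label{prop:units}
For every $k\in\Z$, the ring $\Z[\Gamma(k,0)]$ has a non-trivial unit, and so does $K[\Gamma(k,0)]$ for every field $K$.
\end{prop}

The idea of cancelling denominators in a commutator comes from \cite{OA,BM}. The elements $\eta_\pm$ below, and the way they are used, are taken from \cite{BM}. The new ingredient is the conjugating element $r$, which exists for every $k$.

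\begin{proof}
Let $\Lambda$ be the group ring of $\Gamma(k,0)$ over $K$ or over $\Z$. We compute in $\Lambda_F$, formed over $K$ or $\mathbb Q$ respectively. Put $c=a^{4k+1}$ and $z=c^2=x^{4k+1}$. Then $ay=y^{-1}c$. Also $a$ centralizes $z$ and $b$ inverts it. Hence $(1-z)\Lambda=\Lambda(1-z)$, and $\theta=z+z^{-1}$ is central. Define
\[
f=1-b,\qquad\rho=1+c,\qquad\sigma=(1+a)y=y+y^{-1}c,\qquad v=\sigma\rho^{-1},\qquad r=f^{-1}vf .
\]
We have $\sigma-\rho=(1-y)(y^{-1}c-1)=fh$, where $h=(1+b)(y^{-1}c-1)\in\Lambda$. So $v=1+fh\rho^{-1}$ and $v^{-1}=1-fh\sigma^{-1}$. It follows that
\[
r=1+h\rho^{-1}f,\qquad r^{-1}=1-h\sigma^{-1}f .
\]
Now $\rho^{-1}=(1-z)^{-1}(1-c)$ and $\sigma^{-1}=y^{-1}(1-x)^{-1}(1-a)$, and $1-x$ divides $1-z$. Thus $r^{\pm1}\in(1-z)^{-1}\Lambda$. Since $\theta-2=z^{-1}(1-z)^2$, we obtain
\begin{equation}\label{eq:conj}
(\theta-2)\,r\Lambda r^{-1}\subseteq\Lambda .
\end{equation}

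Put $\eta_\pm=\theta^2+\theta-3\pm(\theta-2)(c+c^{-1})$. As $(c+c^{-1})^2=\theta+2$, we have
\[
\eta_+\eta_-=\theta^4+\theta^3-3\theta^2-2\theta+1=\sum_{i=-4}^4z^i=:\nu .
\]
The element $\nu$ is central and divides $z^9-1$. By \eqref{eq:conj}, the elements $\zeta_\pm=r\eta_\pm r^{-1}$ lie in $\Lambda$, and $\zeta_+\zeta_-=\nu$. Hence, for every $j\in\Z$,
\[
u_j:=\zeta_+z^{9j}\zeta_+^{-1}=1+\zeta_+\,\frac{z^{9j}-1}{\nu}\,\zeta_-\ \in\Lambda .
\]
Since $u_j=u_1^j$, these are units of $\Lambda$.

It remains to show that $u_1$ is non-trivial. For $j\ne0$,
\[
u_j=f^{-1}\cdot v\cdot f\cdot\eta_+\cdot f^{-1}\cdot v^{-1}\cdot(fz^{9j}f^{-1})\cdot v\cdot f\cdot\eta_+^{-1}\cdot f^{-1}\cdot v^{-1}\cdot f .
\]
These thirteen factors lie alternately in $D_b$ and $D_a$. We claim that none lies in $F$. This is clear for $f^{\pm1}$ and $\eta_+^{\pm1}$, in every characteristic. If $v\in F$, then $\sigma=v\rho$ forces $y=v=y^{-1}$, which is false. If $\varphi=fz^{9j}f^{-1}\in F$, then $fz^{9j}=\varphi f$ forces $z^{9j}=\varphi=z^{-9j}$, which is also false.

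So $u_1$ and $u_2$ both have length $13$. A word of odd length is an involution modulo $N$. If $u_1$ were trivial, then $u_2=u_1^2$ would therefore have length $0$, a contradiction.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
We first justify the parenthetical statement. An infinite supersoluble group maps onto $\Z$ or the infinite dihedral group \cite[\S13.3]{Pas}. If $G$ is not virtually nilpotent, then $G$ has Hirsch length three and its Fitting subgroup has Hirsch length two. The quotient is infinite and virtually cyclic, so it maps onto one of the same two groups.

We use the standard fact that a non-trivial torsion-free virtually polycyclic group of Hirsch length at most two is $\Z$, $\Z^2$ or the Klein bottle group. If $G$ maps onto $\Z$, it follows that $G$ is poly-$\Z$, hence locally indicable. So (1) follows from \eqref{eq:chain}. Part (2) is Proposition~\ref{prop:units}.

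Now suppose that $G$ has finite abelianization. By Theorem~\ref{thm:B}, $G$ does not have unique products. We show that either Theorem~\ref{thm:A} applies or $G\cong\Gamma(k,0)$.

Let $G/N$ be infinite dihedral, generated by involutions $Na$ and $Nb$. Then $G=G_a*_NG_b$, where $G_s=\langle N,s\rangle$. Put $V=\Hom(N,\R)$. Each $G_s$ is non-trivial of Hirsch length at most two, so $V^s\cong\Hom(G_s,\R)$ is non-zero. On the other hand, $V^a\cap V^b\cong\Hom(G,\R)=0$. Hence $\dim V\geq2$. It follows that $N\cong\Z^2$, and that each of $A$ and $B$ has eigenvalues $1$ and $-1$.

Such an involution is conjugate in $\mathrm{GL}_2(\Z)$ either to $\operatorname{diag}(1,-1)$ or to the coordinate swap. If $A$ were a swap, every element of $N$ fixed by $a$ would have the form $ee^a$. Then $a^{-2}=ee^a$ for some $e\in N$, and so $(ea)^2=1$, which is impossible. Thus $A$ is diagonalizable over $\Z$, and likewise $B$. In particular $A\equiv B\equiv I\pmod2$.

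So $\frac12(A+B)$ is an integer matrix of trace zero. If its determinant is non-zero, both its eigenvalues have absolute value at least $1$, and Theorem~\ref{thm:A} applies.

Suppose instead that $\ker(A+B)\ne0$. If $Av=-Bv$, then $(A+B)Av=v-B^2v=0$. So this kernel is $A$-invariant and contains an eigenvector of $A$. That vector is fixed by one of $A,B$ and negated by the other. Let $x$ and $y$ generate the subgroups of $N$ fixed by $a$ and $b$ respectively. After interchanging $a$ and $b$ if necessary, we may assume that $b$ inverts $x$. Since $B$ is diagonalizable over $\Z$, the elements $x,y$ form a basis of $N$.

The element $a^2$ is a power of $x$. It is an odd power, because $(x^ia)^2=x^{2i}a^2\ne1$ for all $i$. Replacing $a$ by a suitable $x^ia$, we may assume $a^2=x$. Likewise we may assume $b^2=y$. Finally, $\det A=-1$ and $A\equiv I\pmod2$ give $aya^{-1}=y^{-1}x^{2k}$ for some $k$. Hence $G\cong\Gamma(k,0)$.
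\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
(1) For $\Gamma(k,l)$, in the basis $x=a^2$, $y=b^2$,
\[
A=\begin{pmatrix}1&2k\\0&-1\end{pmatrix},\qquad
B=\begin{pmatrix}-1&0\\2l&1\end{pmatrix},\qquad
A+B=\begin{pmatrix}0&2k\\2l&0\end{pmatrix}.
\]
The eigenvalues of $A+B$ are $\pm2\sqrt{kl}$, so Theorem~\ref{thm:A} applies when $kl\neq0$. When $kl=0$, use Proposition~\ref{prop:units} and the isomorphism $\Gamma(k,l)\cong\Gamma(l,k)$. The abelianization of $\Gamma(k,l)$ is infinite if $kl=1$, and has order $16|kl-1|$ otherwise. The statement about unique products now follows from Theorems~\ref{thm:B} and~\ref{thm:C}(1).

(2) The group $H_4$ is the amalgam of the Klein bottle groups $\langle x_1,x_2\mid x_1^2=x_2^2\rangle$ and $\langle x_3,x_4\mid x_3^2=x_4^2\rangle$ over a common subgroup $N\cong\Z^2$ of index two. This subgroup has the basis
\[
z=x_1^2=x_3^2,\qquad t=x_1x_2=x_3^2(x_3x_4)^{-1}.
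\]
Take $a=x_1$ and $b=x_3$. Both centralize $z$, while $ata^{-1}=z^2t^{-1}$ and $btb^{-1}=t^{-1}$. So $H_4$ is supersoluble, $A+B$ has eigenvalues $2$ and $-2$, and Theorem~\ref{thm:A} applies.

(3) Such a group is torsion-free and virtually polycyclic of Hirsch length three, and it is not virtually nilpotent. The groups $\Gamma(k,0)$ are supersoluble, hence virtually nilpotent. So case (1) or case (3) of Theorem~\ref{thm:C} holds.
\end{proof}

\end{document}
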